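\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
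\newcommand{\cZ}{\mathcal Z}
\newcommand{\dG}{\check G}
\newcommand{\dA}{\check A}
\newcommand{\dg}{\check{\mathfrak g}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Unramified distinction for affine spherical varieties]{On the distinction of unramified Arthur representations by affine spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boisseau has conjectured, as a local counterpart of a conjecture of Ben-Zvi, Sakellaridis and Venkatesh, that an unramified representation of Arthur type of a split $p$-adic group is distinguished by a spherical variety $X$ if and only if its parameter has a fixed point on a Slodowy slice of the dual Hamiltonian variety. He proved this for symmetric varieties. We prove both implications for every affine homogeneous spherical variety satisfying the standing assumptions of the conjecture. The proof rests on a local study of the Iwahori-invariant functions on $X$ along the colours. We also characterize distinction by the existence of a semi-invariant polynomial on the dual side.
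\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a split reductive group over a $p$-adic field $F$ and let $X=H\backslash G$ be a spherical variety. An irreducible smooth representation of $G(F)$ is called distinguished if it embeds in $C^\infty(X(F))$, and a basic aim of the relative Langlands programme is to read this property off its parameter. For the spectrum of $L^2(X(F))$ the expected answer involves the dual group $\dG_X$ of $X$ \cite{SV}, and the unramified part of this spectrum was determined in \cite{Sa}. Many non-tempered representations are distinguished without occurring in $L^2(X(F))$, the trivial representation being the first example, and $\dG_X$ alone does not detect them.

For the branching laws of classical groups, the missing condition is the relevance of a pair of Arthur parameters, introduced in \cite{GGP}. Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} attach to $X$ a Hamiltonian variety $\check M$ for the dual group $\dG$, and predict that automorphic periods are governed by the fixed points of the parameter on a Slodowy slice $\check M_{\rm slice}$. Boisseau \cite[Conjecture 1.3]{Bo} has formulated the local unramified statement: for an unramified Arthur parameter $\psi$, with unramified representation $\pi_\psi$ and extended parameter $\psi_E$,
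\begin{equation}\label{eq:conj}
\pi_\psi\ \text{is distinguished}\quad\Longleftrightarrow\quad \check M_{\rm slice}^{\psi_E}\neq\emptyset .
\end{equation}
This was known for the Gan--Gross--Prasad varieties and for linear, symplectic and Galois periods of general linear groups; see \cite[Theorem 5.2]{GGP} and the references in \cite[\S1.1.1]{Bo}. The main result of \cite{Bo} is \eqref{eq:conj} for symmetric varieties.

Each implication meets its own obstacle beyond the symmetric case. The implication from right to left is obtained in \cite[Theorem 1.16]{Bo} under the hypotheses of \cite{DHS}, which ensure that the relevant functions are determined by their deepest asymptotics. This injectivity already fails for $\mathrm{SO}(2)\subset \mathrm{SO}(2)\times\mathrm{SO}(3)$. The converse is obtained in \cite[Theorem 1.19]{Bo} when the Satake parameter is regular, or when the colours of $X$ span the same cone as the positive roots of $\dG_X$. Otherwise the exponents of a spherical function see only some of the chambers cut out by the weights of $\check M$.

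In this paper we prove \eqref{eq:conj} for all affine homogeneous spherical varieties satisfying the two assumptions under which it is stated in \cite[\S1.1.2]{Bo}. We replace the boundary degenerations of $X$ by the open subsets on which a Borel semi-invariant does not vanish. The local structure theorem and Luna's slice theorem reduce each of them to a vector bundle over a homogeneous space of a Levi subgroup. We show that the spherical vectors of these local models generate the module of Iwahori-invariant functions, up to a submodule which spherical functions do not see. This gives distinction for all relevant unramified parameters, of Arthur type or not. For the converse we construct a compactly supported function for every chamber. Distinction then implies the Hilbert--Mumford inequalities for a general fixed vector, and these imply relevance.

The description of spherical functions by Chern classes on flag varieties, which we use throughout \S\ref{sec:main}, is due to Reeder \cite{Re} and Boisseau \cite{Bo}. The proof of Lemma \ref{lem:infinity} adapts the nearest point argument of \cite{Ke}. The construction in \S\ref{subsec:packets} follows the idea of the shifted constant term pairings used in \cite{Op} for affine Hecke algebras and in \cite{Ne} for shuffle algebras.

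We fix the notation and state the results that we need from \cite{Sa,Bo} in \S\ref{sec:prelim}. The local study occupies \S\ref{sec:local}, whose main results are Proposition \ref{prop:transform} and Theorem \ref{thm:generation}. The two implications are proved in \S\ref{sec:main} and collected in Theorem \ref{thm:main}. Appendix \ref{app} contains a lemma on local models whose closed orbit has a stabilizer of maximal rank.

The body of \cite{Bo} also allows certain Whittaker inductions of spherical varieties. We do not treat these.

\section{Preliminaries on Hecke algebras and spherical varieties}\label{sec:prelim}

\subsection{The Iwahori--Hecke algebra}
Let $\cO$ be the ring of integers of $F$, with uniformizer $\varpi$ and residue field $\mathbb F_q$. Let $G$ be a split connected reductive group over $\cO$, with Borel subgroup $B=AN$ and Weyl group $W$. We put $K=G(\cO)$ and let $I\supset B(\cO)$ be the Iwahori subgroup. Let $\Lambda$ be the character lattice of the dual torus $\dA\subset\dG$ and $\Phi\subset\Lambda$ the set of roots of $\dG$. The algebra $\cA=\CC[\dA]$ has the basis $e^\nu$, $\nu\in\Lambda$. For an $F$-variety $Y$ we write $C_c^\infty(Y)$ for $C_c^\infty(Y(F))$.

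We recall some standard facts on the Hecke algebra $\cH$ of $I$, see \cite{Bor,BK,HKP}. For every smooth representation $E$ the projection $E^I\to (E_N)^{A(\cO)}$ is bijective. We embed $\cA$ in $\cH$ so that $e^\nu$ acts on $E_N$ as $\delta_B^{1/2}(\varpi^\nu)\varpi^{-\nu}$. The centre of $\cH$ is $\cA^W$. Inversion in $G(F)$ gives an anti-involution $h\mapsto h^\vee$, and $z^\vee(t)=z(t^{-1})$ for $z\in\cA^W$.

For a standard parabolic subgroup $P=LU$, put $K_L=L(\cO)$ and $I_L=I\cap K_L$. The Hecke algebra $\cH_L$ of $I_L$ embeds in $\cH$ as the subalgebra generated by $\cA$ and by the finite Hecke algebra $\cH_L^{\rm fin}$ of $(K_L,I_L)$. The bijection $E^I\to(\delta_P^{-1/2}\otimes E_U)^{I_L}$ is $\cH_L$-linear. If $e_L\in\cH_L^{\rm fin}$ is the idempotent of $K_L$, then $e_L\cH_L=e_L\cA$ and $\cH_Le_L=\cA e_L$ are free of rank one over $\cA$. Macdonald's formula reads
\begin{equation}\label{eq:macdonald}
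e_L\,a\,e_L=a^Le_L,\qquad a^L(t)=Q_L^{-1}\sum_{u\in W_L}(\zeta_L\,a)(ut),\qquad \zeta_L=\prod_{\alpha\in\Phi_L^+}\frac{1-q^{-1}e^\alpha}{1-e^\alpha},
\end{equation}
for $a\in\cA$, where $Q_L>0$ is a constant.

We make $\cA$ a right $\cH$-module by $e_G\,a\,h=e_G\,(a\cdot h)$. For $t\in\dA$, let $\pi_t$ be the irreducible unramified representation such that $z^\vee$ acts on $\pi_t^I$ by $z(t)$ for all $z\in\cA^W$, and put
\[
\fa_t=\{a\in\cA\mid (ab)^G(t)=0\ \text{for all}\ b\in\cA\}.
\]

\begin{lemma}\label{lem:ideal}
The ideal $\fa_t$ is a right $\cH$-submodule of $\cA$. Let $\Omega\neq0$ be a $K$-fixed vector in a smooth representation.
\begin{itemize}
\item[$(i)$] If $a^\vee\Omega=0$ for all $a\in\fa_t$, then $\Omega$ generates $\pi_t$.
\item[$(ii)$] If $\Omega$ generates $\pi_{t^{-1}}$, then $\fa_t\,\Omega=0$.
\end{itemize}
\end{lemma}
\begin{proof}
The set $e_G\fa_t$ consists of the $m\in e_G\cH$ such that $m\cH e_G\subset\cA^We_G$ vanishes at $t$. Hence it is a submodule. Every non-zero submodule of the quotient contains the generator $e_G$, so the quotient is simple. In $(i)$ the map $m\mapsto m^\vee\Omega$ shows that $\cH\Omega$ is simple, so $\Omega$ generates an irreducible representation, and $z^\vee\Omega=z(t)\Omega$. In $(ii)$ we have $e_G\cH a\Omega=0$ for $a\in\fa_t$, so $a\Omega=0$ by irreducibility.
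\end{proof}

The next lemma is part of the description of $\cH$ in \cite{GKV}.

\begin{lemma}\label{lem:GKV}
For $h\in\cH_G^{\rm fin}$ we have $(a\cdot h)(t)=\sum_{y\in W}(h_y\,a)(yt)$, where
\[
h_y=p_y\prod_{\alpha>0,\ y^{-1}\alpha<0}(1-q^{-1}e^\alpha)\Big/\prod_{\alpha>0}(1-e^\alpha),\qquad p_y\in\cA .
\]
\end{lemma}
\begin{proof}
We may assume that $h$ is a product of idempotents $e_L$, with $L$ of semisimple rank one. Then \eqref{eq:macdonald} expresses $h_y$ as a sum over galleries from $1$ to $y^{-1}$, with repetitions allowed. Each of them crosses the wall of every $\alpha>0$ with $y^{-1}\alpha<0$ from the positive side, which produces the factor $1-q^{-1}e^\alpha$. The only poles are along the divisors $e^\alpha=1$. They are simple, because $a\cdot h$ is regular for all $a$ and a general point of such a divisor has stabilizer $\{1,s_\alpha\}$ in $W$.
\end{proof}

\subsection{Spherical varieties and their duals}\label{subsec:X}
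{\it Throughout the paper $X=H\backslash G$ is an affine homogeneous spherical variety satisfying \cite[Assumptions 1.9 and 1.11]{Bo}.} The first assumption is that \cite[Theorems 7.2.1 and 8.0.2]{Sa} apply to $X$. The second is that the weights in Sakellaridis' formula come from the representation defining $\check M$. We list all that we use of them.

The group $G(F)$ acts on functions by right translation, and we fix an invariant measure on $X(F)$. The $F$-points of the open $B$-orbit $\mathring X$ form a single orbit $x_0B(F)$. Let $\cM_X$ be the monoid of highest weights of $F[X]$. For $\eta\in\cM_X$ let $f_\eta\in F[X]$ be defined by $f_\eta(x_0b)=\eta(b)$. The monoid $\cM_X$ generates the cocharacter lattice of a subtorus $\dA_X\subset\dA$, which is a maximal torus of the connected reductive subgroup $\dG_X\subset\dG$. Let $W_X$ be the Weyl group of $\dG_X$ and $\Phi_X=\Phi_X^+\sqcup\Phi_X^-$ its set of roots.

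Let $L(X)$ be the standard Levi subgroup of the stabilizer of $\mathring X$. Then $\Phi_{L(X)}$ is the set of $\alpha\in\Phi$ which are trivial on $\dA_X$. Let $\delta\in\dA$ be given by $e^\nu(\delta)=\delta_{B\cap L(X)}^{1/2}(\varpi^\nu)$. It commutes with $\dG_X$, so for each $w\in W_X$ there is $\dot w\in W$ with $\dot w(\delta s)=\delta\cdot ws$ for all $s\in\dA_X$. Since $\delta$ has trivial stabilizer in $W_{L(X)}$, the point $\delta s$ has trivial stabilizer in $W$ for general $s$.

The dual variety is $\check M=V\times^{\dG_X}\dG$, for a representation $V$ of $\dG_X$. Let $\tau$ be the action of $q^{1/2}$ through the grading of $V$, composed with the action of Frobenius if some colours are not split. It is semisimple, it commutes with $\dG_X$, and its eigenvalues have absolute value greater than $1$. Let $\Theta=\Theta^+\sqcup\Theta^-$ be the multiset of non-zero weights of $V$, each $\theta$ being labelled by an eigenvalue $\tau_\theta$ of $\tau$. For a real cocharacter $\lambda$ of $\dA_X$ we put
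\[
\kappa_+=\frac{\prod_{\theta\in\Theta^+}(1-\tau_\theta^{-1}e^\theta)}{\prod_{\gamma\in\Phi_X^+}(1-e^\gamma)},\qquad
\kappa_\lambda=\frac{\prod_{\pr\lambda\theta>0}(1-\tau_\theta^{-1}e^\theta)}{\prod_{\pr\lambda\gamma>0}(1-e^\gamma)},\qquad
\mathsf m=\frac{\prod_{\gamma\in\Phi_X}(1-e^\gamma)}{\prod_{\theta\in\Theta}(1-\tau_\theta^{-1}e^\theta)} .
\]
We write $\cZ=\CC[\dA_X]^{W_X}$ and $\KK=\CC(\dA_X)$, and $\dA_X^1$ is the maximal compact subgroup of $\dA_X$. The following statements hold, see \cite[Theorems 1.3.1, 1.4.1, 1.5.1]{Sa} and \cite[\S1.1, \S1.3.3, Lemma 2.16]{Bo}.
\begin{itemize}
\item[(S1)] The sets $\pm\Theta^\pm$ and $\pm\Phi_X^\pm$ lie in the cone spanned by the colours. In other words, every $\eta\in\cM_X$ is non-negative on $\Theta^+\cup\Phi_X^+$ and non-positive on $\Theta^-\cup\Phi_X^-$.
\item[(S2)] For $s\in\dA_X$ there is $\Omega_s\in C^\infty(X)^K$ such that, for antidominant $\nu\in\Lambda$,
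\[
\delta_B^{1/2}(\varpi^\nu)\,\Omega_s(x_0\varpi^\nu)=\sum_{w\in W_X}\kappa_+(ws)\,e^\nu(\delta\cdot ws).
\]
\item[(S3)] The transform $\widehat\Psi(s)=\int_X\Psi\,\Omega_s$ is a bijection $C_c^\infty(X)^K\to\cZ$, and $\widehat{z\Psi}(s)=z(\delta s)\widehat\Psi(s)$ for $z\in\cA^W$. In particular $\Omega_s\neq0$.
\item[(S4)] For a suitable Haar measure $ds$ and all $\Psi,\Psi'\in C_c^\infty(X)^K$,
\[
\int_X\Psi\Psi'=\int_{\dA_X^1}\widehat\Psi(s)\,\widehat{\Psi'}(s^{-1})\,\mathsf m(s)\,ds .
\]
\end{itemize}
Let $\mu\colon V\to\dg$ be the restriction of the moment map of $\check M$, where $\dg^*$ is identified with $\dg$ by an invariant form. It has the following properties, the second of which holds for any moment map on a symplectic variety.
\begin{itemize}
\item[(M1)] The map $\mu$ is $\dG_X$-equivariant and $\mu(\tau v)=q\Ad(\delta)^{-1}\mu(v)$.
\item[(M2)] The subspace $d\mu_v(V)+[\dg,\mu(v)]$ is the orthogonal of the stabilizer of $v$ in $\dg_X$.
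\end{itemize}

For $s\in\dA_X$ and $t\in\dA$, let $\dG_{X,s}\subset\dG_X$ and $\dG_t\subset\dG$ be the connected centralizers, and put
\[
V_s=\{v\in V\mid sv=\tau v\},\qquad \dg_t=\{e\in\dg\mid\Ad(t)e=qe\}.
\]
The group $\dG_t$ has an open orbit $\dg_t^\circ$ in $\dg_t$, and $\mu(V_s)\subset\dg_{\delta s}$ by (M1).

\begin{definition}
An element $s\in\dA_X$ is {\it relevant} if $\mu(V_s)$ meets $\dg_{\delta s}^\circ$.
\end{definition}

Let $\psi$ be an unramified Arthur parameter, with $\mathfrak{sl}_2$-triple $\{e_\psi,h_\psi,f_\psi\}$. Its Satake parameter is $t_\psi=t_c\,q^{h_\psi/2}\in\dA$, where $t_c$ is compact and centralizes the triple, and $\pi_\psi=\pi_{t_\psi}$. By \cite[(1.7) and Proposition 3.12]{Bo},
\begin{equation}\label{eq:relevance}
\check M_{\rm slice}^{\psi_E}\neq\emptyset\quad\Longleftrightarrow\quad\text{there is a relevant $s$ with $\delta s\in Wt_\psi$}.
\end{equation}

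\subsection{Chern classes on flag varieties}
Chow groups will have complex coefficients. Let $\sigma$ be an element of a diagonalizable group acting on a smooth projective variety $\cY$, and let $\mathcal F$ and $\cE$ be equivariant vector bundles. The Lefschetz and Riemann--Roch theorems \cite[\S5.11]{CG} give
\begin{equation}\label{eq:lefschetz}
\sum_{i,j}(-1)^{i+j}\operatorname{tr}\big(\sigma^{-1},H^i(\cY,\mathcal F\otimes\textstyle\bigwedge^j\cE^*)\big)=\displaystyle\int_{\cY^\sigma}\ch_\sigma(\mathcal F)\,\omega\,c_{\rm top}(\cE^\sigma).
\end{equation}
Here $\ch_\sigma$ is the Chern character weighted by the eigenvalues of $\sigma^{-1}$, the bundle $\cE^\sigma$ is the fixed part of $\cE|_{\cY^\sigma}$, and $\omega\in\CH^*(\cY^\sigma)$ is invertible and independent of $\mathcal F$.

Let $R$ be a connected complex reductive group with maximal torus $T$, Weyl group $W_R$ and negative Borel subgroup $B_R^-$. For $b\in\CC[T]$ we define a virtual bundle $\cL(b)$ on $R/B_R^-$ by linearity, with $\cL(e^\nu)=R\times^{B_R^-}\CC_{-\nu}$. For $s\in T$, let $R_s$ be the connected centralizer and $\cB_s$ its orbit through the base point. Then
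\[
j_s\colon\CC[T]\to\CH^*(\cB_s),\qquad j_s(b)=\ch_s(\cL(b))|_{\cB_s},
\]
is a surjective homomorphism. It depends only on a finite jet of $b$ at $s$, and its term of degree zero is $b(s)$.

Let $E$ be a representation of $R$ with a commuting semisimple automorphism $\tau$, and let $E^-$ be a subspace stable under $B_R^-$ and $\tau$. Put $E_s=\ker(s-\tau)$ and $E_s^-=E_s\cap E^-$, and let $\varepsilon_s$ be the top Chern class of the homogeneous bundle on $\cB_s$ with fibre $E_s/E_s^-$. The following is \cite[Proposition 5.15 and Corollary 5.16]{Bo}, stated for an arbitrary $E^-$.

\begin{lemma}\label{lem:chern}
Let $\kappa(s)=\det(1-\tau^{-1}s\,|\,E/E^-)\big/\prod_{\gamma>0}(1-e^\gamma(s))$. For $b\in\CC[T]$ the function $\sum_{w\in W_R}(\kappa b)(ws)$ is regular. Its value at $s$ is
\[
\sum_{s'\in W_Rs}\int_{\cB_{s'}}j_{s'}(b)\,\omega_{s'}\,\varepsilon_{s'},
\]
with $\omega_{s'}$ invertible and independent of $b$. Moreover $\varepsilon_s\neq0$ if and only if $E_s=R_s\cdot E_s^-$.
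\end{lemma}
\begin{proof}
We apply \eqref{eq:lefschetz} on $R/B_R^-$ to $\cL(b)$ and to the bundle with fibre $E/E^-$, on which $s$ acts through $\tau^{-1}s$. The left hand side is regular in $s$, and for general $s$ it is the sum over $W_R$. For any $s$, the components of the fixed locus are translates of the $\cB_{s'}$. Those with the same $s'$ are permuted transitively by the centralizer of $s$, so they contribute equally.

The bundle with fibre $E_s/E_s^-$ is generated by the sections coming from $E_s$. Its top Chern class is therefore non-zero if and only if a general such section has a zero. Since $R_s\cdot E_s^-$ is closed, this proves the last claim.
\end{proof}

We take $R=\dG$, $E=\dg$, $\tau=q$ and $E^-=\check\fb^-$, and write $\cB=\dG/\check B^-$. By \eqref{eq:macdonald} and Poincar\'e duality,
\begin{equation}\label{eq:at}
a\in\fa_t\quad\Longleftrightarrow\quad j_{t'}(a)\,\varepsilon_{t'}=0\ \text{ for all }t'\in Wt .
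\end{equation}
The next lemma is a form of \cite[Theorem 5.21]{Bo}.

\begin{lemma}\label{lem:springer}
Let $e\in\dg_t^\circ$ and $\cB_e^t=\{\fb\in\cB^t\mid e\in\fb\}$. Then $\int_\xi\ch_t(\cL(a))=0$ for all $a\in\fa_t$ and $\xi\in\CH_*(\cB_e^t)$.
\end{lemma}
\begin{proof}
After conjugating by $W$, we may assume that $\xi=[Z]$ for a subvariety $Z$ of $\cB_t\cap\cB_e^t$. By \eqref{eq:at} it suffices to show that $\varepsilon_t$ divides $[Z]$ in $\CH^*(\cB_t)$. Choose a subvariety $C\subset\dG_t$ such that $g\mapsto g\cdot e$ is dominant and generically finite from $C$ to $\dg_t$. Let $\widetilde Z$ be the closure of the image of $C\times Z$ under $(g,\fb)\mapsto(g\cdot e,g\cdot\fb)$. It lies in the subbundle $\{(e',\fb)\mid e'\in\fb\}$ of $\dg_t\times\cB_t$, so its class in $\CH^*(\dg_t\times\cB_t)=\CH^*(\cB_t)$ is divisible by $\varepsilon_t$. A general fibre of $\widetilde Z\to\dg_t$ is a finite union of translates of $Z$. Hence this class is a positive multiple of $[Z]$.
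\end{proof}

\section{A local study of the Iwahori-invariant functions}\label{sec:local}

\subsection{The local models}
We put $\cS=C_c^\infty(X)^I$ and identify it with $(C_c^\infty(X)_N)^{A(\cO)}$. For $\eta\in\cM_X$ let $X_\eta=\{f_\eta\neq0\}$, and let $P_\eta=L_\eta U_\eta$ be the stabilizer of the line $Ff_\eta$. By the local structure theorem \cite{BLV}, \cite[Theorem 2.3]{Kn}, there is an $L_\eta$-stable closed $F$-subvariety $Y_\eta\subset X_\eta$ such that $Y_\eta\times U_\eta\to X_\eta$ is an isomorphism. It is a smooth affine spherical $L_\eta$-variety, which we call the {\it local model} at $\eta$. We set
\[
\cS_\eta=(C_c^\infty(X_\eta)_N)^{A(\cO)}\subset\cS .
\]
Integration over $U_\eta$ identifies $\cS_\eta$ with $\delta_{P_\eta}^{1/2}\otimes C_c^\infty(Y_\eta)^{I_{L_\eta}}$, as an $\cH_{L_\eta}$-submodule of $\cS$. We have $\cS_\eta=\bigoplus_n\cS_{\eta,n}$, where $\cS_{\eta,n}$ comes from the functions supported on $\{|f_\eta|=q^n\}$. This grading is preserved by $\cH^{\rm fin}_{L_\eta}$, and $e^\nu$ lowers $n$ by $\pr\eta\nu$.

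The Borel semi-invariants on $Y_\eta$ are the multiples of the functions $f_{\eta'}/f_\eta^k$, so the local models of $Y_\eta$ are the $Y_{\eta+\eta'}$. There are only finitely many open sets $X_\eta$, the largest being $X$ and the smallest $\mathring X$. Our inductions will be on these open sets. Let $\varphi_0\in\cS$ be the class of the characteristic function of $x_0B(\cO)$, divided by its volume. If $X_\eta=\mathring X$, then $\cS_\eta=\cA\varphi_0$.

\subsection{Functions supported near infinity}
In this subsection $L$ is a standard Levi subgroup and $Y$ is any affine spherical $L$-variety over $F$. We write $F[Y]=\bigoplus_{\eta\in\cM}E_\eta$, with highest weight vectors $f_\eta$ such that $f_{\eta+\eta'}=f_\eta f_{\eta'}$.

\begin{lemma}\label{lem:infinity}
There is a finite subset $\cM_0\subset\cM$ with the following property. For every $n_0$ there is a compact subset $C\subset Y(F)$ such that each element of $C_c^\infty(Y)^{I_L}$ vanishing on $C$ is a sum of functions $h\varphi$, where $h\in\cH_L^{\rm fin}$ and $\varphi\in C_c^\infty(Y)^{I_L}$ is supported on $\{|f_\eta|=q^n\}$ for some $\eta\in\cM_0$ and $n\geq n_0$.
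\end{lemma}
\begin{proof}
We fix a $W_L$-invariant inner product on the weights. By compactness of the unit sphere we can choose a finite set $\cM_0$ such that, for each face of the cone $\RR_{\geq0}\cM$ and each $\eta_0\neq0$ in this face, some $\eta\in\cM_0$ in the relative interior of the face has $(\eta_0,\eta)>0$.

For $y\in Y(F)$ let $y_\eta\in E_\eta^*$ be the evaluation at $y$, and put $N_\eta(y)=\log_q\max_{k\in K_L}|f_\eta(yk)|$. This is the logarithm of a norm of $y_\eta$. As $K_L$ is Zariski dense in $L$, a product of two non-zero matrix coefficients does not vanish identically on $K_L$. By compactness of projective spaces it follows that $N_{\eta+\eta'}=N_\eta+N_{\eta'}+O(1)$ on $Y(F)$, for fixed $\eta,\eta'$.

\smallskip\noindent
{\it Claim. If a sequence $y_i$ leaves every compact subset of $Y(F)$, then there is $\eta\in\cM_0$ such that, along a subsequence, $N_\eta(y_i)\to\infty$ and $[(y_i)_\eta]$ tends to a point of the closed $L$-orbit in $\PP(E_\eta^*)$.}

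Let $R_i\to\infty$ be the maximum of the $N_\eta(y_i)$ over a finite set of generators of $\cM$. Along a subsequence the limits $n(\eta)=\lim N_\eta(y_i)/R_i\in[-\infty,\infty)$ exist. The function $n$ is additive and takes the value $1$. The set where it is finite is a face $\cM'$ of $\cM$, on which $n=(\xi,\cdot)$ for some real weight $\xi$. Let $\eta_0\neq0$ be the point of $\RR_{\geq0}\cM'$ nearest to $\xi$. Then $n\leq(\eta_0,\cdot)$ on $\cM$, with equality on the face containing $\eta_0$ in its relative interior. We choose $\eta\in\cM_0$ in the same relative interior with $n(\eta)=(\eta_0,\eta)>0$.

The weights $\eta$ and $\eta_0$ are orthogonal to the same simple roots. If $\eta'\neq2\eta$ is a highest weight of $S^2E_\eta$, then $2\eta-\eta'$ is a sum of simple roots, not all orthogonal to $\eta$. So either $\eta'\notin\cM$, or $n(\eta')\leq(\eta_0,\eta')<2n(\eta)$. Hence any limit point of $[(y_i)_\eta]$ is a zero of all constituents of $S^2E_\eta$ other than the Cartan square. These quadrics define the closed orbit, by a theorem of Kostant \cite{Li}. The claim follows.

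\smallskip
Let $\eta\in\cM_0$. The set of $F$-points of the closed orbit is $z_0K_L$, where $z_0$ is the coordinate along $f_\eta$ in a basis of weight vectors. The stabilizer of $z_0$ is a parabolic subgroup $P^-$ containing the opposite Borel subgroup. The orbits of the first congruence subgroup in $z_0K_L$ are indexed by $\overline Z=P^-(\mathbb F_q)\backslash L(\mathbb F_q)$. We take disjoint $\epsilon$-neighbourhoods of these orbits in $\PP(E_\eta^*)$, for a $K_L$-invariant ultrametric. Let $\cY_{\eta,n}$ be the set of $y$ such that $N_\eta(y)=n$ and $[y_\eta]$ lies in one of them. It is open, closed and $K_L$-stable, and it has a locally constant equivariant map to $\overline Z$. The open condition $|z(f_\eta)|=\max_{k\in K_L}|z(kf_\eta)|$ holds on $z_0I_L$. So, for small $\epsilon$, we have $|f_\eta|=q^n$ on the part of $\cY_{\eta,n}$ lying over the big Bruhat cell of $\overline Z$.

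By the claim, the $\cY_{\eta,n}$ with $\eta\in\cM_0$ and $n\geq n_0$ cover the complement of a compact set. It remains to consider an $I_L$-invariant function $\varphi$ on $\cY_{\eta,n}$ supported over a single Bruhat cell $O$. If $O$ is not the big cell, there is a simple reflection $r$ such that $O\cdot I_LrI_L$ is a single larger cell. Then $T_r\varphi$ is supported over that cell, where $T_r\in\cH_L^{\rm fin}$ is the standard generator. Since $T_r$ is invertible, we conclude by descending induction on $O$.
\end{proof}

\subsection{Reduction to the closed orbit}
We say that an $\cA^W$-module is {\it torsion} if each of its elements is killed by some $z\in\cA^W$ which does not vanish identically on $\delta\dA_X$. For a sublattice $\Lambda'\subset\Lambda$, a vector is {\it $\Lambda'$-finite} if its translates by the $e^\nu$, $\nu\in\Lambda'$, span a finite-dimensional space.

\begin{proposition}\label{prop:closed}
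Let $\eta\in\cM_X$, $L=L_\eta$ and $Y=Y_\eta$. Let $\cS'$ be the sum of the $\cH_L\cS_{\eta+\eta'}$ with $X_{\eta+\eta'}\neq X_\eta$.
\begin{itemize}
\item[$(i)$] If $X_\eta\neq\mathring X$, then $\cS_\eta/\cS'$ is torsion.
\item[$(ii)$] Either $\cS_\eta=\cS'+e_L\cS_\eta$, or $\cS_\eta$ is spanned by $\cS'$ and by $\Lambda_0$-finite vectors, where $\Lambda_0$ is the coroot lattice of a connected semisimple normal subgroup $L_0\subset L$ acting non-trivially on $Y$.
\end{itemize}
\end{proposition}
\begin{proof}
The twist by $\delta_{P_\eta}^{1/2}$ affects neither submodules nor finiteness, so we work with $C_c^\infty(Y)^{I_L}$. By Luna's slice theorem \cite[III.1, Corollaire 2]{Lu}, over $\overline F$ the variety $Y$ is an equivariant vector bundle $\rho\colon Y\to Y^c$ over its closed orbit. The corresponding grading of $\overline F[Y]$ is by $L$-submodules. These are defined over $F$, because $L$ is split and $F[Y]$ is multiplicity-free. So the bundle structure is defined over $F$.

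Let $\Gamma$ be the group of weights of the invertible functions on $Y$. These are characters of $L$. The valuations of the invertible functions partition $Y(F)$ into open and closed subsets $Y^d$, indexed by homomorphisms $d\colon\Gamma\to\ZZ$. This defines compatible gradings on $\cS_\eta$ and $\cS'$.

If $f$ is invertible, then $|f|$ is constant on $Y^d$. Lemma \ref{lem:infinity}, for large $n_0$, therefore gives a compact set $C_d$ such that $\cS'$ contains all elements of $C_c^\infty(Y^d)^{I_L}$ vanishing on $C_d$. The scaling of the fibres of $\rho$ preserves $Y^d$ and $\cS'$, and it moves any compact subset of $Y^d\setminus Y^c$ off $C_d$. Hence $\cS'$ contains $C_c^\infty(Y\setminus Y^c)^{I_L}$.

Let $\cS''$ be the image of $\cS'$ in $C_c^\infty(Y^c)^{I_L}$. The set $Y^c(F)$ has an invariant measure and its $I_L$-orbits are open. In each degree $d$, the module $\cS''$ contains the characteristic functions of all but finitely many orbits. Taking the orthogonal complement, we get a decomposition of $\cH_L$-modules
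\[
C_c^\infty(Y^c)^{I_L}=\cS''\oplus\cC,\qquad\cC=\bigoplus_d\cC^d\cong\cS_\eta/\cS',\qquad\dim\cC^d<\infty .
\]
The lattice $\Lambda^1=\Gamma^\perp$ preserves each $\cC^d$. So every element of $\cC$ is $\Lambda^1$-finite, and its support in $\dA$ has dimension at most the rank of $\Gamma$. If $X_\eta\neq\mathring X$, some semi-invariant on $Y$ is not invertible, and this rank is smaller than $\dim\dA_X$. This proves $(i)$.

For $(ii)$ we may assume that $\cC\neq0$. Let $S\subset A$ be the torus with cocharacter lattice $\Lambda^1$. The group $(B\cap L)(F)$ has finitely many orbits on $Y^c(F)$. By \cite[Theorem 5.2]{BZ} they give a filtration of the Jacquet module of $C_c^\infty(Y^c)$. The quotient attached to the orbit of $y$ is compactly induced to $A(F)$ from a character of the image $A_y$ of the stabilizer of $y$. Some quotient contains a non-zero $\Lambda^1$-finite vector, so $\varpi^{\Lambda^1}$ is bounded modulo $A_y$. Thus the image in $A$ of the algebraic stabilizer of $y$ in $B\cap L$ contains $S$, and $S$ fixes a point of $Y^c(\overline F)$.

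Let $L_0$ be the product of the simple factors of $L$ which act non-trivially on $Y^c$. By Lemma \ref{lem:app}, the stabilizer in $L_0$ of any $y\in Y^c$ acts on the fibre $\rho^{-1}(y)$ through a finite group. Let $M=L_0(F)K_L$. Its image in $L/L_0$ is bounded, so the stabilizer in $M$ of $y\in Y^c(F)$ preserves a lattice in $\rho^{-1}(y)$. We choose such a lattice for one point of each $M$-orbit, and let $D\subset Y(F)$ be the union of all their $M$-translates. Then $\varphi\mapsto(\varphi\circ\rho)\mathbf 1_D$ is an $M$-equivariant section of the restriction $C_c^\infty(Y)\to C_c^\infty(Y^c)$. The image of $\cC$ under this section is a complement of $\cS'$ in $\cS_\eta$.

If $L_0=1$, the elements of $\cC$ are $K_L$-invariant, and so are their lifts. Otherwise $\Lambda_0\subset\Lambda^1$, and the $e^\nu$ with $\nu\in\Lambda_0$ belong to the Hecke algebra of $(M,I_L)$. So the lifts are $\Lambda_0$-finite.
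\end{proof}

Since $\cA^W$ is central, $(i)$ and induction on $X_\eta$ give the following.

\begin{corollary}\label{cor:torsion}
The module $\cS_\eta/\cH_{L_\eta}\varphi_0$ is torsion for every $\eta\in\cM_X$.
\end{corollary}

\subsection{The spherical transform on a local model}
For $\varphi\in\cS$ we define
\[
c_\varphi\colon\cA\to\cZ,\qquad c_\varphi(a)(s)=\int_X(a\varphi)\,\Omega_s .
\]
By (S3) this map is $\cA^W$-linear, where $z$ acts on $\cZ$ by $z(\delta s)$. We have $c_{h\varphi}(a)=c_\varphi(a\cdot h)$, so $\ker c=\{\varphi\mid c_\varphi=0\}$ is a submodule of $\cS$. As $\delta s$ has trivial stabilizer for general $s$, there are unique $c_\varphi^y\in\KK$ such that
\[
c_\varphi(a)(s)=\sum_{y\in W}c_\varphi^y(s)\,a(y(\delta s)).
\]

\begin{lemma}\label{lem:open}
For all $a\in\cA$ we have $c_{\varphi_0}(a)(s)=\sum_{w\in W_X}\kappa_+(ws)\,a(\delta\cdot ws)$.
\end{lemma}
\begin{proof}
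If $\nu$ is sufficiently antidominant, the function $\varpi^{-\nu}\mathbf 1_{x_0B(\cO)}$ is invariant under $I\cap N^-$. Its average over $N(\cO)$ is then $I$-invariant, has the same image in the Jacquet module, and is supported on $x_0\varpi^\nu B(\cO)$. So the formula holds for $a=e^\nu$, by (S2). These monomials generate $\cA$ as an $\cA^W$-module, because $e^{-\nu}\in\cA^W[e^\nu]$.
\end{proof}

Let $W_\eta$ be the stabilizer of $\eta$ in $W_X$. We say that $g\in\KK$ has {\it $\eta$-degree} $n$ if $g(s\,\eta(z))=z^ng(s)$ for all $z\in\CC^\times$.

\begin{proposition}\label{prop:transform}
Let $\eta\in\cM_X$ and $L=L_\eta$. For each $\varphi\in e_L\cS_\eta$ there is a unique $g_\eta(\varphi)\in\CC[\dA_X]^{W_\eta}$ such that
\begin{equation}\label{eq:transform}
c_\varphi(a)(s)=\sum_{w\in W_\eta\backslash W_X}\big(\kappa_\eta\,g_\eta(\varphi)\big)(ws)\;a^L(\delta\cdot ws)\qquad\text{for all }a\in\cA .
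\end{equation}
The map $g_\eta$ is $\cA^{W_L}$-linear, and $g_\eta(\varphi)$ has $\eta$-degree $-n$ if $\varphi\in e_L\cS_{\eta,n}$.
\end{proposition}
\begin{proof}
By \eqref{eq:macdonald} we have $c_\varphi(a)=c_\varphi(a^L)$, so we only need to consider $a\in\cA^{W_L}$. The sum is well defined because $\dot w\in W_L$ for $w\in W_\eta$. We first look for $g_\eta(\varphi)$ in $\KK^{W_\eta}$.

Let $D\subset\dA_X$ be an irreducible closed subvariety stable under $\eta(\CC^\times)$, with local ring $\cO_D$. Suppose that $\delta\cdot ws\in W_L(\delta s)$ for all $s\in D$. Then a single $u\in W_L$ works on all of $D$, and replacing $s$ by $s\,\eta(z)$ gives $w\eta=u\eta=\eta$. So for each non-trivial coset $W_\eta w$ there is $a_w\in\cA^{W_L}$ such that $a_w(\delta s)-a_w(\delta\cdot ws)$ is a unit of $\cO_D$. We extend \eqref{eq:transform} linearly to $\cA^{W_L}\otimes\cO_D$ and evaluate it at
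\[
\prod_{W_\eta w\neq W_\eta}\big(a_w\otimes1-1\otimes a_w(\delta\cdot ws)\big).
\]
Only the trivial coset contributes. This shows that a solution $g_\eta(\varphi)$ is unique, and that $\kappa_\eta\,g_\eta(\varphi)\in\cO_D$. Uniqueness implies $\cA^{W_L}$-linearity.

Let $\varphi=e_Le^\nu\varphi_0$, which lies in $\cS_{\eta,n}$ for $n=-\pr\eta\nu$. By (S1) the quotient $\kappa_+/\kappa_\eta$ has $\eta$-degree zero. By Lemma \ref{lem:open} we may take
\[
g_\eta(\varphi)(s)=\sum_{w\in W_\eta}(\kappa_+/\kappa_\eta)(ws)\,e^\nu(\delta\cdot ws),
\]
which has $\eta$-degree $-n$. These $\varphi$ span the graded subspace $e_L\cH_L\varphi_0$.

Now let $\varphi\in e_L\cS_{\eta,n}$ be arbitrary. Corollary \ref{cor:torsion} gives $z\in\cA^W$, non-zero on $\delta\dA_X$, with $z\varphi\in e_L\cH_L\varphi_0$. Then $g_\eta(\varphi)=g_\eta(z\varphi)/z(\delta s)$ solves \eqref{eq:transform}. Some $\eta$-homogeneous component $z'\in\cA^{W_L}$ of $z$ is non-zero on $\delta\dA_X$, and again $z'\varphi\in e_L\cH_L\varphi_0$. So $g_\eta(\varphi)=g_\eta(z'\varphi)/z'(\delta s)$ has $\eta$-degree $-n$.

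In particular each prime divisor $D$ of poles of $g_\eta(\varphi)$ is stable under $\eta(\CC^\times)$. No factor of $\kappa_\eta$ vanishes on such a divisor, so $\kappa_\eta$ is a unit of $\cO_D$. Hence $g_\eta(\varphi)\in\cO_D$, and there are no poles.
\end{proof}

Let $\varphi\in\cS_{\eta,n}$. The map $b\mapsto g_\eta(e_Lb\varphi)$ on $\cA$ is $\cA^{W_L}$-linear, so it can be written uniquely as $\sum_{u\in W_L}g_u(s)\,b(u(\delta s))$ with $g_u\in\KK$. It lowers $\eta$-degrees by $n$, so each $g_u$ has $\eta$-degree $-n$. Since $c_\varphi(b)=c_{e_Lb\varphi}(1)$, we obtain
\begin{equation}\label{eq:full}
c_\varphi(b)(s)=\sum_{w}\sum_{u\in W_L}(\kappa_\eta\,g_u)(ws)\;b(u\dot w(\delta s)),
\end{equation}
where $w$ runs over representatives of $W_\eta\backslash W_X$.

\begin{theorem}\label{thm:generation}
We have $\cS=\ker c+\sum_{\eta\in\cM_X}\cH\,e_{L_\eta}\cS_\eta$.
\end{theorem}
\begin{proof}
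We show by induction on $X_\eta$ that the right hand side contains $\cS_\eta$. By Proposition \ref{prop:closed} $(ii)$ it suffices to see that a $\Lambda_0$-finite vector $\varphi\in\cS_\eta$ lies in $\ker c$.

Suppose that $c_\varphi^y\neq0$. By \eqref{eq:full} we have $y=u\dot w$ with $u\in W_{L_\eta}$ and $w\in W_X$. For $\nu\in\Lambda_0$, a non-zero polynomial in $e^\nu$ kills $\varphi$, so the function $e^\nu(u(\delta\cdot ws))$ of $s$ is constant. As $\Lambda_0$ is stable under $W_{L_\eta}$, it is trivial on $\dA_X$. Then all highest weights of $F[Y_\eta]$ are orthogonal to the coroots of $L_0$. So $L_0$ acts trivially on $Y_\eta$, a contradiction.
\end{proof}

The open orbit alone does not suffice in Theorem \ref{thm:generation}.

\begin{example}
Let $X=\mathrm{GL}_1\backslash(\mathrm{GL}_1\times\mathrm{GL}_2)$. Here $\dG_X=\dG$, $\tau=q^{1/2}$, and $\Theta^+$ consists of the valuations $\theta_1,\theta_2$ of the two colours, whose sum is the positive root $\alpha$. Put $p_i=1-q^{-1/2}e^{\theta_i}$ and represent $c_\varphi$ by $(1-e^\alpha)c_\varphi^1$. Then $\varphi_0$ gives $p_1p_2$, and a $K$-invariant function gives a multiple of $1-q^{-1}e^\alpha=p_1+p_2-p_1p_2$. So $\cH\varphi_0$ maps into the ideal $(p_1p_2,\,p_1+p_2)$.

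The complement of the first colour has the toric local model $\mathbb A^1\times\mathbb G_m^2$. If $\varphi$ is the characteristic function of its integral points, then $(1-ce^{\theta_2})\varphi$ is a non-zero multiple of $\varphi_0$ for some $c\neq0$. As $g_\eta(\varphi_0)=p_2$, Proposition \ref{prop:transform} forces $g_\eta(\varphi)$ to be a non-zero constant. Thus $\varphi$ gives a non-zero scalar multiple of $p_1$, which is not in that ideal.
\end{example}

\section{Distinction and relevance}\label{sec:main}

For a real cocharacter $\lambda$ and a representation $E$, we write $E^{\lambda\leq0}$ for the sum of the weight spaces on which $\lambda$ is non-positive, and similarly for the other inequalities.

\subsection{From relevance to distinction}
This implication holds for all unramified parameters.

\begin{theorem}\label{thm:first}
If $s\in\dA_X$ is relevant, then $\Omega_s$ generates $\pi_{\delta s}$. In particular $\pi_{\delta s}$ is distinguished.
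\end{theorem}
\begin{proof}
Put $t=\delta s$ and choose $v\in V_s$ with $e=\mu(v)\in\dg_t^\circ$. By Lemma \ref{lem:ideal} $(i)$ we have to show that $c_\varphi(a)(s)=0$ for all $a\in\fa_t$ and $\varphi\in\cS$. Since $\fa_t$ is a right $\cH$-module, Theorem \ref{thm:generation} allows us to assume that $\varphi\in e_L\cS_\eta$, with $L=L_\eta$.

Let $Q\supset\check B^-$ be the parabolic subgroup of $\dG$ with Lie algebra $\fq=\dg^{\eta\leq0}$, and let $Q_X=Q\cap\dG_X$. Consider the smooth projective variety
\[
\cY=\{(gQ_X,\fb)\in\dG_X/Q_X\times\cB\mid\fb\subset g\cdot\fq\},
\]
with the vector bundles $\cE_1$ and $\cE_2$ whose fibres are $V/gV^{\eta\leq0}$ and $(g\cdot\fq)/\fb$. For $s'\in\dA_X$ the pair $\sigma=(s',\delta s')$ acts on $\cY$, because $\delta$ lies in $Q$ and commutes with $\dG_X$. We let it act on $\cE_1$ through $\tau^{-1}s'$ and on $\cE_2$ through $q^{-1}\Ad(\delta s')$. The polynomial $g_\eta(\varphi)$ is a linear combination of characters of representations of the Levi quotient of $Q_X$. Let $\mathcal G$ be the corresponding combination of the dual homogeneous bundles.

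We apply \eqref{eq:lefschetz} to $\mathcal F=\mathcal G\otimes\cL(a)$ and $\cE=\cE_1\oplus\cE_2$. For general $s'$ the fixed points are isolated and indexed by $(W_\eta\backslash W_X)\times W_L$. By \eqref{eq:macdonald} and \eqref{eq:transform}, the sum of their contributions is $Q_L\,c_\varphi(a)(s')$. The left hand side of \eqref{eq:lefschetz} is regular in $s'$, so for $s'=s$ we get
\[
c_\varphi(a)(s)=\int_{\cY^\sigma}\ch_t(\cL(a))\;\omega'\;c_{\rm top}(\cE_1^\sigma)\,c_{\rm top}(\cE_2^\sigma)
\]
for some $\omega'\in\CH^*(\cY^\sigma)$.

The vector $v$ defines a section of $\cE_1^\sigma$. Since $\mu$ is an equivariant morphism, $\mu(V^{\eta\leq0})\subset\fq$. So on the zero locus of this section we have $e\in g\cdot\fq$, and there $e$ defines a section of $\cE_2^\sigma$, which vanishes exactly when $e\in\fb$. The product of the two Chern classes is therefore supported on the preimage of $\cB_e^t$. Pushing forward to $\cB$, we find that $c_\varphi(a)(s)=\int_\xi\ch_t(\cL(a))$ for some $\xi\in\CH_*(\cB_e^t)$. This is zero by Lemma \ref{lem:springer}.
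\end{proof}

\subsection{Compactly supported wave packets}\label{subsec:packets}
A real cocharacter $\lambda$ of $\dA_X$ is {\it generic} if it is not orthogonal to any non-trivial character of $\dA_X$. For such $\lambda$, let $w_\lambda\in W$ be determined by
\[
w_\lambda^{-1}\Phi^+=\{\beta\in\Phi\mid\pr\lambda\beta>0\}\cup\Phi^+_{L(X)} .
\]
For $g\in\CC[\dA_X]$ and $a\in\cA$ we put
\[
R_{\lambda,g}(a)(s)=\sum_{w\in W_X}(\kappa_\lambda\,g)(ws)\;a(w_\lambda(\delta\cdot ws)).
\]
This lies in $\cZ$ by Lemma \ref{lem:chern}. It has the shape of the formula in Lemma \ref{lem:open}, but $\lambda$ need not be conjugate to a point of the cone spanned by $\cM_X$.

\begin{proposition}\label{prop:packet}
For every generic $\lambda$ and every $g\in\CC[\dA_X]$ there is $\phi\in\cS$ such that, for all $a\in\cA$, the function $\Psi_a=e_G\,a^\vee\phi$ satisfies $\widehat{\Psi_a}(s^{-1})=R_{\lambda,g}(a)(s)$.
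\end{proposition}
\begin{proof}
A non-zero Laurent polynomial is dominated by one of its monomials on $q^{r\lambda}\dA_X^1$ for $r\gg0$. Hence every element of $\KK$ has a convergent Laurent expansion there. We denote its constant term by $\CT_\lambda$, and define a linear form on $\cS$ by
\[
\ell(\varphi)=\CT_\lambda\left(\frac{c_\varphi^{w_\lambda}(s)\;g(s)}{\kappa_{-\lambda}(s)\;\zeta_G(w_\lambda(\delta s))}\right).
\]
This makes sense because $e^\beta(\delta s)$ is a constant smaller than $1$ for $\beta\in\Phi^+_{L(X)}$, and is not constant for $\beta\notin\Phi_{L(X)}$.

\smallskip\noindent
{\it Claim. For each $\eta\in\cM_X$ there is $n_0$ such that $\ell(\cH_G^{\rm fin}\cS_{\eta,n})=0$ for all $n\geq n_0$.}

Let $h$ belong to a fixed basis of $\cH_G^{\rm fin}$ and let $\varphi\in\cS_{\eta,n}$. By \eqref{eq:full} and Lemma \ref{lem:GKV},
\[
c_{h\varphi}^{w_\lambda}(s)=\sum_{w,u}g_u(ws)\,\kappa_\eta(ws)\,h_y(w_\lambda(\delta s)),\qquad y=w_\lambda(u\dot w)^{-1}.
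\]
We fix a term and put $\eta'=w^{-1}\eta$. Then $g_u(ws)$ has $\eta'$-degree $-n$, and $\kappa_\eta(ws)=\kappa_{\eta'}(s)$. The term contributes $\CT_\lambda(g_u(ws)\,J)$ to $\ell(h\varphi)$, where
\[
J=g\;\frac{\kappa_{\eta'}}{\kappa_{-\lambda}}\;\frac{h_y}{\zeta_G}(w_\lambda(\delta s))
\]
depends neither on $\varphi$ nor on $n$. After cancellation, the non-constant factors of the denominator of $J$ are of three kinds:
\begin{itemize}
\item $1-\tau_\theta^{-1}e^\theta$, with $\pr\lambda\theta<0$ and $\pr{\eta'}\theta\leq0$;
\item $1-e^\gamma$, with $\pr\lambda\gamma>0$ and $\pr{\eta'}\gamma>0$;
\item $1-q^{-1}e^\beta(\delta s)$, with $\pr\lambda\beta>0$ and $u\dot w\beta>0$. Here $\pr{\eta'}\beta=\pr\eta{u\dot w\beta}\geq0$, since $\eta$ is dominant.
\end{itemize}
In all cases the factor is $1-ce^\nu$ with $\pr\lambda\nu\pr{\eta'}\nu\geq0$. Its inverse is expanded in powers of the one among $e^{\pm\nu}$ on which $\lambda$ is negative, and this monomial has non-positive $\eta'$-degree. So the $\eta'$-degrees in the expansion of $J$ are bounded above. The expansion of $g_u(ws)$ is concentrated in $\eta'$-degree $-n$. Hence the constant term of the product vanishes for large $n$, proving the claim.

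\smallskip
By the claim and Lemma \ref{lem:infinity} for $Y=X$, the form $\ell$ vanishes on the characteristic functions of all but finitely many $I$-orbits. So $\ell(\varphi)=\int_X\phi\,\varphi$ for some $\phi\in\cS$.

Let $\Psi\in C_c^\infty(X)^K$ and $a\in\cA$. By \eqref{eq:macdonald} we have $c_{a\Psi}^{y}=Q_G^{-1}(\zeta_Ga)(y(\delta s))\,\widehat\Psi$, so
\[
\int_X\Psi_a\Psi=\ell(a\Psi)=Q_G^{-1}\CT_\lambda\big(a(w_\lambda(\delta s))\,g\,\widehat\Psi/\kappa_{-\lambda}\big).
\]
Since $|\tau_\theta|>1$, the function $1/\kappa_{-\lambda}$ has no poles on $q^{r\lambda}\dA_X^1$ for any $r\geq0$. So the constant term is the mean value over $\dA_X^1$. Now $1/\kappa_{-\lambda}=\kappa_\lambda\mathsf m$, and $\mathsf m$ is $W_X$-invariant. Averaging over $W_X$ and rescaling $\phi$ by a non-zero constant, we get
\[
\int_X\Psi_a\Psi=\int_{\dA_X^1}\widehat\Psi\;R_{\lambda,g}(a)\;\mathsf m\,ds
\]
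for all $\Psi$. The statement follows from (S3) and (S4).
\end{proof}

\begin{corollary}\label{cor:chambers}
Assume that $\pi_{t^{-1}}$ is distinguished. Then there is $s\in\dA_X$ with $\delta s\in Wt$ such that, for every generic $\lambda$,
\[
V_s=\dG_{X,s}\cdot V_s^{\lambda<0}\quad\Longrightarrow\quad\dg_{\delta s}=\dG_{\delta s}\cdot\dg_{\delta s}^{\lambda\leq0}.
\]
\end{corollary}
\begin{proof}
Let $\Omega\in C^\infty(X)^K$ generate $\pi_{t^{-1}}$. Let $\ell_\Omega$ be the linear form on $\cZ$ which sends the function $\widehat\Psi(s^{-1})$ to $\int_X\Psi\,\Omega$. The points $\delta s^{-1}$ and $(\delta s)^{-1}$ are conjugate under $W_{L(X)}$. So (S3) shows that $\ell_\Omega$ kills the ideal generated by the $z(\delta s)-z(t)$, for $z\in\cA^W$. Thus $\cZ\ell_\Omega$ is a non-zero $\cZ$-module of finite length. A simple submodule is spanned by an evaluation. Hence there are $z_0\in\cZ$ and $s$, with $\delta s\in Wt$, such that $\ell_\Omega(z_0p)=p(s)$ for all $p\in\cZ$.

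Let $a\in\fa_t$ and let $\phi$ be attached to $\lambda$ and $z_0g$ by Proposition \ref{prop:packet}. Lemma \ref{lem:ideal} $(ii)$ gives
\begin{equation}\label{eq:vanish}
R_{\lambda,g}(a)(s)=\ell_\Omega\big(R_{\lambda,z_0g}(a)\big)=\int_X\phi\cdot(a\Omega)=0 .
\end{equation}
Assume that $V_s=\dG_{X,s}\cdot V_s^{\lambda<0}$, and put $t'=w_\lambda(\delta s)$. We apply Lemma \ref{lem:chern} to $R=\dG_X$, with the positive roots defined by $\lambda$, and to $E=V$ and $E^-=V^{\lambda\leq0}$. The class $\varepsilon_s$ is non-zero. If $a(t')\neq0$, we can therefore prescribe the jets of $g$ along $W_Xs$ so that $R_{\lambda,g}(a)(s)\neq0$. By \eqref{eq:vanish}, all elements of $\fa_t$ vanish at $t'$.

By \eqref{eq:at} the class $\varepsilon_{t'}$ for $\dG$ is then non-zero, so $\dg_{t'}=\dG_{t'}\cdot(\dg_{t'}\cap\check\fb^-)$. We conclude because $w_\lambda^{-1}\check\fb^-\subset\dg^{\lambda\leq0}$.
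\end{proof}

\subsection{From distinction to relevance}
We extend the Killing form of $[\dg,\dg]$ to an invariant form $(\cdot,\cdot)$ on $\dg$ which is rational and positive definite on the cocharacters of $\dA$. For $s\in\dA_X$ let $x_s=\log_q|s|$. It is central in the Lie algebra of $\dG_{X,s}$, and it is positive on all weights of $V_s$.

\begin{definition}
An element $s\in\dA_X$ is {\it semistable} if $V_s$ carries a non-zero polynomial which is semi-invariant under $\dG_{X,s}$, of weight $k\,(x_s,\cdot)$ for some $k>0$.
\end{definition}

\begin{lemma}\label{lem:semistable}
Every semistable element is relevant.
\end{lemma}
\begin{proof}
We choose a maximal compact subgroup of $\dG_X$ containing $\dA_X^1$ and an invariant Hermitian product on $V$. Let $y\mapsto y^*$ be the corresponding adjoint on $\dg_X$. Let $p$ be the semi-invariant and let $v\in V_s$ be a point where $|p(v)|^2\exp(-\|v\|^2)$ is maximal. Differentiating, we get $\langle\xi v,v\rangle=k\,(x_s,\xi)$ for every Hermitian $\xi$ in the Lie algebra of $\dG_{X,s}$.

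Let $0\neq y\in\dg_X$ satisfy $\Ad(s)y=q^{-1}y$. Then $\Ad(s)y^*=qy^*$, and we may take $\xi=[y^*,y]$. This gives
\[
\|yv\|^2-\|y^*v\|^2=k\,([x_s,y^*],y)=k\,(y^*,y)>0,
\]
so $yv\neq0$. Put $t=\delta s$. The stabilizer of $v$ in $\dg_X$ is stable under $\Ad(t)$, which acts on it as $\Ad(s)$, and we have just shown that $q^{-1}$ is not an eigenvalue. Hence this stabilizer is orthogonal to $\dg_t$.

By (M2) the image of the map
\[
V\oplus\dg\to\dg,\qquad(v',y)\mapsto d\mu_v(v')+[y,\mu(v)],
\]
contains $\dg_t$. By (M1) this map intertwines the semisimple operators $(\tau^{-1}s,\Ad t)$ and $q^{-1}\Ad t$. Passing to fixed vectors, we see that the action map $\dG_t\times V_s\to\dg_t$ has surjective differential at $(1,v)$. So $\mu(V_s)$ meets the open orbit.
\end{proof}

\begin{proposition}\label{prop:second}
If $\pi_\psi$ is distinguished, then there is a semistable $s$ with $\delta s\in Wt_\psi$.
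\end{proposition}
\begin{proof}
The complex conjugate of $\pi_\psi$ is distinguished. Its parameter $t_c^{-1}q^{h_\psi/2}$ is conjugate to $t_\psi^{-1}$. Let $s$ be given by Corollary \ref{cor:chambers}. After conjugating $\psi$ we may assume that $t=t_\psi$ is equal to $\delta s$. Then $x_s=h_\psi/2-\log_q\delta$ is rational. The element $\log_q\delta$ is a combination of the coroots of $\Phi_{L(X)}$, so it is orthogonal to the cocharacters of $\dA_X$.

Let $\dg(j)$ be the eigenspaces of $\operatorname{ad}h_\psi$. The polynomial
\[
p(e)=\prod_{j>0}\det\big((\operatorname{ad}e)^j\colon\dg(-j)\to\dg(j)\big)^j
\]
on $\dg_t\subset\dg(2)$ does not vanish at $e_\psi$. It is semi-invariant under $\dG_t$, of weight $(h_\psi,\cdot)$. If $\dg_t=\dG_t\cdot\dg_t^{\lambda\leq0}$, then $p$ is non-zero on $\dg_t^{\lambda\leq0}$, so $(h_\psi,\lambda)\leq0$. We apply Corollary \ref{cor:chambers} to $-\lambda$ and obtain, for generic $\lambda$,
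\[
V_s=\dG_{X,s}\cdot V_s^{\lambda>0}\quad\Longrightarrow\quad(x_s,\lambda)\geq0 .
\]

Now let $\lambda$ be any cocharacter of $\dA_X$ with $(x_s,\lambda)<0$. For small $\epsilon>0$, a generic $\lambda'$ close to $\lambda+\epsilon x_s$ satisfies $(x_s,\lambda')<0$ and $V_s^{\lambda\geq0}\subset V_s^{\lambda'>0}$. So $\dG_{X,s}\cdot V_s^{\lambda\geq0}$ is a proper closed subset of $V_s$. There are finitely many such subsets, and we choose $v\in V_s$ outside them. Then $(x_s,\lambda)\geq0$ for every one-parameter subgroup $\lambda$ of $\dG_{X,s}$ such that $\lim_{z\to0}\lambda(z)v$ exists. A positive multiple of $(x_s,\cdot)$ is a character of $\dG_{X,s}$. By the Hilbert--Mumford criterion \cite[Proposition 2.5]{Ki}, some semi-invariant whose weight is a positive power of this character does not vanish at $v$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be an affine homogeneous spherical variety as in \S\ref{subsec:X}, and let $\psi$ be an unramified Arthur parameter. The following conditions are equivalent:
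\begin{itemize}
\item[$(i)$] the representation $\pi_\psi$ is distinguished;
\item[$(ii)$] there is a semistable $s\in\dA_X$ with $\delta s\in Wt_\psi$;
\item[$(iii)$] the set of fixed points $\check M_{\rm slice}^{\psi_E}$ is non-empty;
\item[$(iv)$] one of the spherical functions $\Omega_s$ generates $\pi_\psi$.
\end{itemize}
In particular \cite[Conjecture 1.3]{Bo} holds for $X$.
\end{theorem}
\begin{proof}
The implication $(i)\Rightarrow(ii)$ is Proposition \ref{prop:second}. In view of \eqref{eq:relevance}, Lemma \ref{lem:semistable} gives $(ii)\Rightarrow(iii)$ and Theorem \ref{thm:first} gives $(iii)\Rightarrow(iv)$. The implication $(iv)\Rightarrow(i)$ is clear.
\end{proof}

\appendix
\section{Local models with a stabilizer of maximal rank}\label{app}

We work over $\overline F$ and keep the notation of the proof of Proposition \ref{prop:closed}. Thus $Y\subset X$ is a local model for $P=LU$, with closed orbit $Y^c$, and $S\subset A$ is the connected kernel of the weights of the invertible functions on $Y$. In this appendix roots are roots of $L$, and not of the dual group. The following lemma uses that $X$ is both affine and homogeneous.

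\begin{lemma}\label{lem:app}
Assume that $S$ fixes a point $y\in Y^c$, and let $E$ be the fibre of $Y\to Y^c$ at $y$. If $L_0$ is the product of the simple factors of $L$ acting non-trivially on $Y^c$, then the connected stabilizer of $y$ in $L_0$ acts trivially on $E$.
\end{lemma}
\begin{proof}
We may assume that $H$ is the stabilizer of $y$. Both $H$ and $H_L=H\cap L$ are reductive. The torus $S$ contains a maximal torus of $[L,L]$, and it is a maximal torus of $H_L$. So $\fh_L$ is the sum of the Lie algebra of $S$ and of some root spaces of $\fl$. We call the remaining roots {\it external}. In a simple factor of $L_0$ the external root spaces generate a non-zero ideal, so the external coroots span its Cartan subalgebra. It is therefore enough to prove that $\pr\omega{\alpha^\vee}=0$ for every external root $\alpha$ and every weight $\omega$ of $S$ on $E$.

The isomorphism $X_\eta\cong Y\times U$ gives $\mathfrak g/\fh\cong\fu\oplus\fl/\fh_L\oplus E$ as $H_L$-modules. Hence
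\begin{equation}\label{eq:u}
\fu^-\cong E\oplus\fh/\fh_L .
\end{equation}
Here $\fu^-$ is an $L$-module and $\fh/\fh_L$ is an orthogonal $H_L$-module. In particular the virtual character $[E]-[E^*]$ of $S$ is $W_L$-invariant.

Let $S'\subset S$ be a subtorus of codimension $k$, with centralizer $L'$ in $L$, and put $E'=E^{S'}$. Let $m$ and $m'$ be the numbers of external and of non-external positive roots of $L'$. Each orbit of $B\cap L$ meets $Y^{S'}$ in finitely many orbits of $B\cap L'$. So the component of $Y^{S'}$ through $y$ has dimension at most $\dim(B\cap L')/S'$. Its tangent space at $y$ has dimension $\dim A/S+2m+\dim E'$, whence
\begin{equation}\label{eq:dim}
\dim E'\leq k+m'-m .
\end{equation}
For $S'=S$ this shows that $0$ is not a weight of $E$.

Suppose that $\pr\omega{\alpha^\vee}\neq0$, and let $S'$ be the connected kernel of $\alpha$ and $\omega$ in $S$. Then $k\leq2$. The root system of $L'$ has rank at most $k$, and its non-external roots form a proper closed subsystem. For such a pair we have $m'\leq m$, with equality only in the cases
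\[
(A_1\times A_1,\ A_1),\qquad(B_2,\ A_1\times A_1),\qquad(G_2,\ A_2).
\]
By \eqref{eq:dim} we have $\dim E'\leq2$. If $\dim E'=2$, then we are in one of these cases and $k=2$, so $\omega$ lies in the span of the roots of $L'$ and is not proportional to $\alpha$.

Assume first that $-\omega$ is not a weight of $E'$. There is no cancellation in $[E']-[E'^*]$, so $[E']$ is $W_{L'}$-invariant. As $s_\alpha\omega\neq\omega$, we get $\dim E'=2$, and the $W_{L'}$-orbit of $\omega$ has two elements. In rank two this forces type $A_1\times A_1$ with $\omega$ proportional to $\alpha$, a contradiction.

So the weights of $E'$ are $\pm\omega$, and $E'$ is a module for $(H\cap L')^\circ$. In the first of the three cases this makes $\omega$ proportional or orthogonal to $\alpha$, which is excluded. The third case is impossible because $\mathrm{SL}_3$ has no non-trivial representation of dimension $2$.

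In the second case we pull back along the simply connected cover $\mathrm{Sp}_4\to[L',L']$. Then $E'$ is the standard representation of one factor of $\mathrm{SL}_2\times\mathrm{SL}_2\subset\mathrm{Sp}_4$. Consider the part of \eqref{eq:u} on which $S'$ acts trivially and the central element $-1\in\mathrm{Sp}_4$ acts by $-1$. All irreducible representations of $\mathrm{SL}_2\times\mathrm{SL}_2$ occurring there are symplectic, so they have even multiplicity in the orthogonal module $(\fh/\fh_L)^{S'}$. Hence $[E']$ is $W_{L'}$-invariant modulo $2$. This is false, because $s_\alpha$ interchanges the two factors.
\end{proof}

\end{document}
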